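# The Hara–Yoshida theorem without the ℚ-Gorenstein hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Hara–Yoshida comparison of test ideals and multiplier ideals to all normal varieties. The de Fernex–Hacon multiplier ideal always reduces modulo $p\gg0$ to the test ideal, once the latter is perturbed slightly along the non-ℚ-Gorenstein locus. If $\mathfrak a$ vanishes on that locus, then $\mathcal J(\mathfrak a^t)$ reduces to $\tau(\mathfrak a^t)$ itself for every $t>0$ that is not a jumping number. Both qualifications are necessary. In particular, we construct an isolated normal singularity $X$ over $\overline{\mathbb Q}$ such that $\mathcal J(X)$ fails to reduce to the test ideal at every large prime. This answers in the negative a question of Schwede and of de Fernex–Docampo–Takagi–Tucker.

## 1. Introduction

Let $X$ be a normal variety over an algebraically closed field $k$ of characteristic zero. Let $\Delta\ge0$ be a ℚ-divisor, $\mathfrak a$ a nonzero ideal sheaf and $t\ge0$ a real number. Spread these data out over a finitely generated ℤ-algebra $\Lambda\subset k$. A statement holds *for general $s$* if it holds at all closed points of a dense open subset of $\operatorname{Spec}\Lambda$.

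Write $\mathcal J$ for the multiplier ideal of de Fernex–Hacon [dFH] and $\tau$ for the big test ideal. Neither requires $K_X+\Delta$ to be ℚ-Cartier. Consider the statement
$$\tau(X_s,\Delta_s,\mathfrak a_s^t)=\mathcal J(X,\Delta,\mathfrak a^t)_s\quad\text{for general }s.\tag{HY}$$

### Previous results

The main theorem of Hara and Yoshida [HY, Theorems 3.4 and 6.8], which extends [Ha] and [Sm], is (HY) for ℚ-Gorenstein $X$ and $\Delta=0$. It has since been extended to:

- pairs with $K_X+\Delta$ ℚ-Cartier, by Takagi [Ta, Theorem 3.2];
- numerically ℚ-Gorenstein varieties with a ℚ-Cartier boundary, and hence all normal surfaces, by de Fernex, Docampo, Takagi and Tucker [dFDTT, Theorem 1];
- triples for which the algebra of $-K_X-\Delta$ is finitely generated, by Chiecchio, Enescu, Miller and Schwede [CEMS, Theorem 6.4].

The inclusion $\mathcal J_s\subseteq\tau$ is known in general. Whether equality holds on every normal variety is asked in [Sch, Remark 6.2] and [dFDTT, §2].

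Two recent results also concern arbitrary normal varieties. Ajit [Aj2] showed that $\tau$ is computed by a single boundary, but without control under reduction. Ajit and Apsley [AA] showed that a singularity is of klt type exactly when the $F$-signatures of its reductions are bounded away from zero. Their proof relates splittings to log discrepancies uniformly in $p$ by means of a separable Noether normalization, a tool we also use.

### New results

**Theorem A.** *Let $(X,\Delta,\mathfrak a^t)$ be arbitrary. Let $\mathfrak c$ be a nonzero ideal sheaf such that $K_X+\Delta$ is ℚ-Cartier on $U=X\setminus V(\mathfrak c)$, or more generally such that* (HY) *holds on $U$. Then for each sufficiently small $\varepsilon>0$,*
$$\tau(X_s,\Delta_s,\mathfrak a_s^t\mathfrak c_s^{\varepsilon})=\mathcal J(X,\Delta,\mathfrak a^t)_s\quad\text{for general }s.$$
*Consequently, for general $s$,*
$$\mathfrak c_s\cdot\tau(X_s,\Delta_s,\mathfrak a_s^t)\subseteq\mathcal J(X,\Delta,\mathfrak a^t)_s\subseteq\tau(X_s,\Delta_s,\mathfrak a_s^t).$$
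*If $\Delta=0$, $U$ is ℚ-Gorenstein and the exponents are rational, the same statements hold for the finitistic test ideal $\tau^{\rm fg}$ originally defined in* [HY].

The open set of $s$ depends on $\varepsilon$. One may always take $\mathfrak c$ to be the radical ideal of the locus where $K_X+\Delta$ is not ℚ-Cartier. The three extensions listed above are cases in which $\mathfrak c=\mathcal O_X$ is allowed.

Call $t>0$ a *jumping number* if $\mathcal J(X,\Delta,\mathfrak a^{t'})\ne\mathcal J(X,\Delta,\mathfrak a^t)$ for all $t'<t$. There are at most countably many jumping numbers.

**Corollary B.** *Suppose that $K_X+\Delta$ is ℚ-Cartier outside $V(\mathfrak a)$. For $0\le t'<t$ and general $s$,*
$$\mathcal J(X,\Delta,\mathfrak a^t)_s\subseteq\tau(X_s,\Delta_s,\mathfrak a_s^t)\subseteq\mathcal J(X,\Delta,\mathfrak a^{t'})_s .$$
*In particular,* (HY) *holds for every $t>0$ that is not a jumping number.*

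This applies, for instance, to every nonzero proper ideal on the germ of any isolated normal singularity. The next theorem shows that neither the perturbation in Theorem A nor the exception in Corollary B can be removed.

**Theorem C.** *There are normal affine varieties $X$, each smooth outside one point $o$, with the following properties.*

1. *$X$ is defined over $\overline{\mathbb Q}$, and $\mathcal J(X)_s\subsetneq\tau(X_s)$ at all but finitely many primes $s$.*
2. *$X$ is defined over $\overline{\mathbb Q}$ and has dimension $5$. For some ideal $\mathfrak a$ with $V(\mathfrak a)=\{o\}$, we have $\mathcal J(X,\mathfrak a)_s\subsetneq\tau(X_s,\mathfrak a_s)$ at all but finitely many primes.*
3. *As in* (2)*, but with $\dim X=3$, at all primes of large residue characteristic $p\equiv2\pmod 5$.*
4. *$X$ is a complex threefold, and $\mathcal J(X)_s\subsetneq\tau(X_s)$ for a Zariski dense set of closed points $s$.*

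Thus the question of [Sch] and [dFDTT] has a negative answer in dimension three, the smallest possible dimension. By (1), the answer remains negative if one asks for equality only at infinitely many primes. We do not decide whether strongly $F$-regular type implies klt type.

## 2. Preliminaries

### Reduction modulo $p$

We enlarge and localize $\Lambda$ freely. This is harmless by Chevalley's theorem, because test ideals commute with finite extensions of a finite ground field.

We use the standard consequences of generic freeness. For finitely many given data and general $s$, reduction preserves normality, geometric integrality, smoothness and ampleness. It commutes with colon ideals, divisorial sheaves, proper direct images, section rings of ample divisors, and divisors of rational functions and forms. The difficulty in (HY) is that it involves infinitely many divisorial sheaves.

### Multiplier ideals

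Theorem A is local, so let $X=\operatorname{Spec}R$. Fix a nonzero rational top form $\omega$ with $K_X=\operatorname{div}\omega\ge0$, and use $K_Y=\operatorname{div}_Y\omega$ on every birational model $Y$. For $m\geq1$ with $m\Delta$ integral, put
$$D=K_X+\Delta\ge0,\qquad \mathfrak b_m=\mathcal O_X(-mD)\subseteq R .$$
For a prime divisor $E\subset Y$, write $v=\operatorname{ord}_E$. For a rational top form $\eta$, put $v^+(\eta)=1+\operatorname{ord}_E\eta$.

Let $\mathfrak z=\prod\mathfrak a_i^{t_i}$ be a formal product of nonzero ideals with $t_i\geq0$, and put $v(\mathfrak z)=\sum t_iv(\mathfrak a_i)$. Let $Y$ be a log resolution of $\mathfrak b_m\prod\mathfrak a_i$. Let $Z$ be the divisor on $Y$ with coefficients $v(\mathfrak b_m)/m+v(\mathfrak z)$. Define
$$\mathcal J_m(\mathfrak z)=H^0(Y,K_Y-\lfloor Z\rfloor)=\Big\{f:\ v^+(f\omega)>\frac{v(\mathfrak b_m)}m+v(\mathfrak z)\ \text{ for all }E\subset Y\Big\}.\tag{1}$$
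This ideal does not depend on $Y$, and it grows when $m$ is replaced by a multiple. Its value for sufficiently divisible $m$ is $\mathcal J(X,\Delta,\mathfrak z)$.

Formula (1) shows that $\mathcal J_m$, and hence $\mathcal J$, is unchanged when the exponents increase slightly. In particular, the jumping numbers are countable. By [dFH, Theorem 1.1], $\mathcal J(X,\mathfrak a)$ equals the classical ideal $\mathcal J(X,\Gamma,\mathfrak a)$ for some $\Gamma\ge0$ with $K_X+\Gamma$ ℚ-Cartier.

### The Cartier operator and test ideals

Let $K$ be a function field of dimension $n$ over a finite field, and let $q=p^e$. Let $x_1,\dots,x_n$ be a separating transcendence basis. The monomials $x^\beta$ with $\beta\in\{0,\dots,q-1\}^n$ form a basis of $K$ over $K^q$. The iterated Cartier operator on top forms is
$$\mathcal C^e\Big(\sum_\beta f_\beta^q\,x^\beta\,dx\Big)=f_{(q-1,\dots,q-1)}\,dx .$$
It is independent of the $x_i$, commutes with finite separable extensions, and satisfies $\mathcal C^e(f^q\eta)=f\,\mathcal C^e(\eta)$; see [BK, §1.3]. We use two further properties.

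- **(C1)** For a prime divisor $E$ on a normal model, $\operatorname{ord}_E\mathcal C^e\eta\ge\lfloor(\operatorname{ord}_E\eta)/q\rfloor$. Hence $v^+(\mathcal C^e\eta)\ge v^+(\eta)/q$.
- **(C2)** If $\eta\ne0$, then $\mathcal C^e(x^\beta\eta)\ne0$ for some $\beta\in\{0,\dots,q-1\}^n$.

The first holds because $\mathcal C^e$ preserves regular forms. The second holds because the forms $x^\beta\eta$ span all top forms over $K^q$.

In characteristic $p$, the elements of $\operatorname{Hom}_R(F^e_*R(\lceil(q-1)\Delta\rceil),R)$ are exactly the maps
$$\phi_h(f)=\mathcal C^e(hf\omega)/\omega,\qquad\operatorname{div}h\ge(q-1)D .$$
The test ideal $\tau(X,\Delta,\mathfrak z)$ is the smallest nonzero ideal $I$ such that
$$\phi_h\Big(I\cdot\prod\mathfrak a_i^{\lceil t_i(q-1)\rceil}\Big)\subseteq I$$
for all $e\geq1$ and all such $h$.

We use the standard formal properties of $\tau$ [HT, Sch, BSTZ]. It localizes, it is monotone in the boundary, the ideals and the exponents, and it obeys the usual rules for formal exponents. A principal factor $(h)^u$ may be traded for the boundary $u\operatorname{div}h$.

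The following inclusion is known; compare [dFDTT, §3].

**Lemma 1.** *For general $s$, we have $\mathcal J(X,\Delta,\mathfrak z)_s\subseteq\tau(X_s,\Delta_s,\mathfrak z_s)$.*

*Proof.* Choose $m$ with $\mathcal J(X,\Delta,\mathfrak z)=\mathcal J_m(\mathfrak z)$. After increasing the exponents slightly, we may assume $t_i=n_i/r$, where $r\ge2$ is a multiple of $m$. Take general elements $h_0\in\mathfrak b_m^{r/m}$ and $h_i\in\mathfrak a_i^{n_i}$, and put
$$\Delta'=\frac1r\sum_{i\ge0}\operatorname{div}h_i-K_X\ \ge\ \Delta+\frac1r\sum_{i\ge1}\operatorname{div}h_i .$$
Then $K_X+\Delta'$ is ℚ-Cartier, and $\mathcal J(X,\Delta')=\mathcal J_m(\mathfrak z)$ by Bertini's theorem on $Y$. Takagi's theorem gives $\mathcal J(X,\Delta')_s=\tau(X_s,\Delta'_s)$ for general $s$. By monotonicity, this ideal lies in $\tau(X_s,\Delta_s,\mathfrak z_s)$. ∎

## 3. Proof of Theorem A

### An estimate that is uniform in $p$

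In Lemmas 2 and 3, $R$ is a normal domain of finite type over a finite field $\kappa$, with $\omega$, $D\geq0$ and $\mathfrak b_m$ as above. We assume given:

> (∗) a Noether normalization $P=\kappa[x_1,\dots,x_n]\subseteq R$, an element $\theta\in R$ generating $\operatorname{Frac}R$ over $\operatorname{Frac}P$, and a monic polynomial $Q$ over $P$ with $Q(\theta)=0$ and $g:=Q'(\theta)\ne0$.

Let $v=\operatorname{ord}_E$, where $E$ is a prime divisor on a normal variety proper and birational over $\operatorname{Spec}R$.

The next lemma adapts the Hochster–Huneke method for test elements and symbolic powers [HH1, §6], [HH2]. It controls all multiples of $D$ by a single one.

**Lemma 2.** *If $h\ne0$ and $\operatorname{div}h\ge rD$ for an integer $r\ge1$, then*
$$\frac{v(h)}r\ \ge\ \frac{v(\mathfrak b_m)-v(g)}m .$$

*Proof.* Put $K=\operatorname{Frac}R$. The extension $K/\operatorname{Frac}P$ is separable, so $\theta$ generates $K^{1/q}$ over $\operatorname{Frac}(P^{1/q})$. The ring $P^{1/q}$ is normal, and $R^{1/q}$ is integral over it. The classical conductor formula therefore gives $gR^{1/q}\subseteq P^{1/q}[\theta]$. Thus every $f\in R$ has a unique expansion
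$$g^qf=\sum_{\beta\in\{0,\dots,q-1\}^n}x^\beta\,\psi_\beta(f)^q,\qquad\psi_\beta(f)\in R .$$

The maps $\psi_\beta:R\to R$ are additive and satisfy $\psi_\beta(a^qf)=a\psi_\beta(f)$. Localizing at height one primes shows that $\psi_\beta(\mathfrak b_{qm})\subseteq\mathfrak b_m$. Hence $g^q\mathfrak b_{qm}\subseteq\mathfrak b_m^{[q]}$.

Since $h^{\lceil qm/r\rceil}\in\mathfrak b_{qm}$, we obtain
$$q\,v(g)+\lceil qm/r\rceil\,v(h)\ge q\,v(\mathfrak b_m).$$
Divide by $qm$ and let $q\to\infty$. ∎

**Lemma 3.** *Every $f\in\tau(R,\Delta,\mathfrak z)$ satisfies*
$$v^+(f\omega)\ \ge\ \frac{v(\mathfrak b_m)-v(g)}m+v(\mathfrak z).\tag{2}$$
*If $\Delta=0$, so does every $f\in\tau^{\rm fg}(\mathfrak z)$.*

*Proof.* Put $b=(v(\mathfrak b_m)-v(g))/m$ and $y=b+v(\mathfrak z)$. By (C1) and Lemma 2, every map $\phi_h$ satisfies
$$v^+(\phi_h(f)\,\omega)\ \ge\ \frac{(q-1)b+v^+(f\omega)}q.\tag{3}$$
The set $I=\{f\in R: v^+(f\omega)\ge y\}$ is a nonzero ideal. If $f\in I$ and $a\in\prod\mathfrak a_i^{\lceil t_i(q-1)\rceil}$, then (3) gives
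$$v^+(\phi_h(af)\,\omega)\ge\frac{(q-1)y+y}q=y .$$
So $\tau\subseteq I$ by minimality.

Now let $\Delta=0$, and let $\mathbf E=\bigoplus_{\mathfrak m}E_R(R/\mathfrak m)$. By definition, $\tau^{\rm fg}(\mathfrak z)$ is the common annihilator of the tight closures $0_N^{*\mathfrak z}$, for finitely generated $N\subseteq\mathbf E$. Suppose that each $\mathfrak a_i$ has $r$ generators. Fix $q$ and put
$$\mathfrak d_q=\prod\mathfrak a_i^{\max(0,\lfloor t_iq\rfloor-r)},\qquad I_q=\sum_h\phi_h(\mathfrak d_q).$$

Let $z\in\mathbf E$ be killed by $I_q$. The isomorphism
$$F^e_*R\otimes\mathbf E\cong\operatorname{Hom}(\operatorname{Hom}(F_*^eR,R),\mathbf E)$$
shows that $\mathfrak d_qz^q=0$ in $\mathbb F^e(\mathbf E)$. This relation already holds in $\mathbb F^e(N)$ for some finitely generated submodule $N\ni z$. For every power $q'$ of $p$, the pigeonhole principle gives $\prod\mathfrak a_i^{\lceil t_iqq'\rceil}\subseteq\mathfrak d_q^{[q']}$. Hence $z\in0_N^{*\mathfrak z}$.

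It follows that $\tau^{\rm fg}(\mathfrak z)\subseteq\operatorname{Ann}_R\operatorname{Ann}_{\mathbf E}I_q=I_q$. By (3), each $f\in\tau^{\rm fg}(\mathfrak z)$ satisfies
$$v^+(f\omega)\ge\frac{(q-1)b+v(\mathfrak d_q)+v^+(\omega)}q .$$
Letting $q\to\infty$ gives (2). ∎

If $mD$ is Cartier, Lemma 2 is obvious without the term $v(g)$, and so (2) holds without that term. Together with Lemma 1, this gives the known statement (HY) for triples with $K_X+\Delta$ ℚ-Cartier. It therefore suffices to prove Theorem A assuming that (HY) holds on $U$.

### Removing the error term

Return to characteristic zero, and write $\mathcal J=\mathcal J(X,\Delta,\mathfrak a^t)=\mathcal J_{m_0}(\mathfrak a^t)$.

**Step 1: choices.** Choose a Noether normalization $P\subseteq R$ and a primitive element $\theta\in R$ with minimal polynomial $Q$. Put $g=Q'(\theta)$. Since $gR\subseteq P[\theta]$, the reductions of these data satisfy (∗) for general $s$.

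Choose $0<\delta\le1$ and an integer $N\ge1$ such that
$$\mathcal J_{m_0}(\mathfrak a^tg^\delta\mathfrak c^\delta)=\mathcal J,\qquad(\mathcal J:\mathfrak c^N)=(\mathcal J:\mathfrak c^{N+1}).$$
Fix $0<\varepsilon\le\delta$. Then choose a multiple $m$ of $m_0$ with
$$\varepsilon\delta\ge N/m.\tag{4}$$
We have
$$\mathcal J=\mathcal J_m(\mathfrak a^t)=\mathcal J_m(\mathfrak a^tg^\delta)=\mathcal J(X,\Delta,\mathfrak a^t\mathfrak c^\varepsilon).$$

Let $Y$ be a log resolution of $g\,\mathfrak b_m\mathfrak a\mathfrak c$. For general $s$, the following hold:

- $(\mathfrak b_m)_s=\mathcal O_{X_s}(-mD_s)$;
- $(\mathcal J_s:\mathfrak c_s^N)=(\mathcal J_s:\mathfrak c_s^{N+1})$, so this ideal is the saturation of $\mathcal J_s$ with respect to $\mathfrak c_s$;
- formula (1) on $Y_s$ computes $\mathcal J_s$, both for $\mathfrak z=\mathfrak a^t$ and for $\mathfrak z=\mathfrak a^tg^\delta$;
- $\tau(X_s,\Delta_s,\mathfrak a_s^t)$ and $\mathcal J_s$ agree on $U_s$;
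- $\mathcal J_s\subseteq\tau(X_s,\Delta_s,\mathfrak a_s^t\mathfrak c_s^\varepsilon)$, by Lemma 1.

**Step 2: the reverse inclusion.** Let $0\neq f\in\tau(X_s,\Delta_s,\mathfrak a_s^t\mathfrak c_s^\varepsilon)$, and let $v$ be the valuation of a prime divisor on $Y_s$. Dropping the subscript $s$ inside $v$, put
$$\mu=v^+(f\omega)-\frac{v(\mathfrak b_m)}m-t\,v(\mathfrak a).$$
To prove $f\in\mathcal J_s$, we must show that $\mu>0$. Lemma 3 gives
$$\mu\ \ge\ \varepsilon\,v(\mathfrak c)-v(g)/m.\tag{5}$$
Over $U_s$, the element $f$ lies in $\mathcal J_s$. Hence $\mathfrak c_s^Nf\subseteq\mathcal J_s$. Formula (1) for $\mathfrak a^tg^\delta$ then gives
$$\mu\ >\ \delta\,v(g)-N\,v(\mathfrak c).\tag{6}$$
Add $N$ times (5) to $\varepsilon$ times (6). By (4),
$$(N+\varepsilon)\,\mu>(\varepsilon\delta-N/m)\,v(g)\ge0 .$$
This proves the equality in Theorem A.

**Step 3: the two inclusions.** Let $0\ne c\in\mathfrak c_s$. We have $c^{q-1}\in\mathfrak c_s^{\lceil\varepsilon(q-1)\rceil}$ and
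$$c\,\phi_h(af)=\phi_h(a\,c^{q-1}\cdot cf).$$
Since $\mathcal J_s=\tau(X_s,\Delta_s,\mathfrak a_s^t\mathfrak c_s^\varepsilon)$, the ideal $(\mathcal J_s:c)$ is stable under the maps defining $\tau(X_s,\Delta_s,\mathfrak a_s^t)$. It therefore contains that test ideal. This is the first inclusion, and Lemma 1 is the second.

**Step 4: the finitistic test ideal.** We always have $\tau\subseteq\tau^{\rm fg}$. At a maximal ideal $\mathfrak m\in U_s$, the definition and [HY, Definition-Theorem 6.5] give
$$\tau^{\rm fg}(R_s,\mathfrak a_s^t)\subseteq\tau^{\rm fg}((R_s)_{\mathfrak m},\mathfrak a_s^t)=\tau((R_s)_{\mathfrak m},\mathfrak a_s^t)=(\mathcal J_s)_{\mathfrak m}.$$
So (6) holds for $f\in\tau^{\rm fg}(\mathfrak a_s^t\mathfrak c_s^\varepsilon)$. So does (5), by Lemma 3, and Step 2 applies unchanged.

Finally, $\mathfrak c_s\cdot0^{*\mathfrak a_s^t\mathfrak c_s^\varepsilon}\subseteq0^{*\mathfrak a_s^t}$ in every module, because $\varepsilon\le1$. Thus $\mathfrak c_s\tau^{\rm fg}(\mathfrak a_s^t)\subseteq\tau^{\rm fg}(\mathfrak a_s^t\mathfrak c_s^\varepsilon)=\mathcal J_s$. This completes the proof of Theorem A. ∎

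*Proof of Corollary B.* The first inclusion is Lemma 1. For the second, apply Theorem A with exponent $t'$, with $\mathfrak c=\mathfrak a$, and with a small $\varepsilon<t-t'$. ∎

## 4. Divisors that become big modulo $p$

The counterexamples start from divisors that are not big but have big reductions. Examples at infinitely many primes are known; see [CKT, §4]. Langer [La] found nef line bundles that fail to be nef at almost all primes.

The section used in (a) below is a partial Hasse invariant on a flag bundle, as in Ekedahl–van der Geer [EvdG] and Goldring–Koskivirta [GK]. The bundle in (b) and its destabilizing section are due to Brenner [Br]. We give the arguments in the form we need.

**Proposition 4.** *There are smooth projective varieties $V$ over $\overline{\mathbb Q}$, each with a nef divisor $M$ that is not big, such that:*

- (a) *$\dim V=4$, and $M_s$ is big at all but finitely many primes;*
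- (b) *$\dim V=2$, and $M_s$ is big at all primes of large residue characteristic $p\equiv2\pmod5$.*

*Proof.* In both cases, $\pi:V=\mathbb P(\mathcal E)\to B$ is the bundle of rank one quotients of a nef rank two bundle, and $M=\xi$ is the tautological class.

Let $\lambda$ be a nef and big divisor on $B$. Then $\xi+\pi^*\lambda$ is nef with positive top self-intersection, so it is big. A multiple of it is ample plus effective, so it stays big for general $s$. To prove that $\xi_s$ is big, it therefore suffices to find $j>0$ with
$$H^0(V_s,\ j\xi-\pi^*\lambda)\ne0.\tag{7}$$

**(a)** Choose a smooth projective threefold $B$ carrying a family $f:\mathcal X\to B$ of stable curves of genus two, such that $B\to\overline M_2$ is surjective. Such a family exists by [dJ, 2.24] and resolution of singularities. Put $\mathcal E=f_*\omega_{\mathcal X/B}$, $\lambda_i=c_i(\mathcal E)$ and $\lambda=\lambda_1$. We use three classical facts.

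- The Hodge bundle $\mathcal E$ is nef in characteristic zero [Fu, Ka].
- One has $c(\mathcal E)c(\mathcal E^\vee)=1$ with rational coefficients, so $\lambda_1^2=2\lambda_2$ [Mu, §5].
- On the moduli stack $\overline{\mathcal M}_2$, one has $\lambda_1^3=1/2880>0$ [Mu, Part III].

Thus $\lambda$ is nef and big. The relation $\xi^2=\lambda_1\xi-\lambda_2$ gives
$$\xi^4=\lambda_1^3-2\lambda_1\lambda_2=0 .$$
So $\xi$ is nef and not big.

On $B_s$, Frobenius acts on $R^1f_*\mathcal O=\mathcal E^\vee$. Dualizing gives a map $\psi:\mathcal E\to F^*\mathcal E$. For general $s$, some fibre of the family consists of two projective lines glued at $0,1,\infty$. For that curve,
$$H^1(\mathcal O)=\operatorname{coker}\big(\kappa(s)^2\to\kappa(s)^3\big).$$
Frobenius acts coordinatewise, and hence bijectively. Thus $\psi\ne0$.

The kernel of $\pi^*\mathcal E\to\mathcal O(\xi)$ is $\mathcal O(\pi^*\lambda-\xi)$. Consider the composite
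$$\mathcal O(\pi^*\lambda-\xi)\longrightarrow\pi^*\mathcal E\xrightarrow{\ \psi\ }F^*\pi^*\mathcal E\longrightarrow\mathcal O(p\xi).$$
On a fibre of $\pi$ where $\psi$ has matrix $(a_{ij})\ne0$, it is the binary form
$$y_2(a_{11}y_1^p+a_{12}y_2^p)-y_1(a_{21}y_1^p+a_{22}y_2^p).$$
The four monomials are distinct, so this form is nonzero. This proves (7) with $j=p+1$.

**(b)** Let $B$ be the curve $x^5+y^5+z^5=0$, let $\lambda=\mathcal O_B(1)$, and let
$$\mathcal E=\ker\big((x^2,y^2,z^2):\mathcal O_B(1)^{3}\to\mathcal O_B(3)\big).$$
This bundle has degree zero, and it is semistable in characteristic zero [Br]. Hence it is nef [Laz, Theorem 6.4.15], and $\xi^2=0$.

Let $p=5l+2$. There are binary forms $a,b,c$ of degree $l$ over $\mathbb F_p$, not all zero, with
$$a\,u^{2l+1}+b\,w^{2l+1}+c\,(-u-w)^{2l+1}=0 ,$$
because this is a system of $3l+2$ linear equations in $3l+3$ unknowns. Substitute $u=x^5$ and $w=y^5$. Since $5(2l+1)=2p+1$, the triple $(xa,yb,zc)$ is a nonzero syzygy of $(x^{2p},y^{2p},z^{2p})$, with entries of degree $p-1$.

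This syzygy defines a nonzero map $\mathcal O(1)\to F^*\mathcal E$ on $B_s$. Pull it back and compose with $F^*\pi^*\mathcal E\to\mathcal O(p\xi)$. On a general fibre, the result is a nonzero combination of $y_1^p$ and $y_2^p$. This proves (7) with $j=p$. ∎

## 5. Proof of Theorem C

We regard sections of divisors as rational functions, and we omit the subscript $s$ on divisors.

### A criterion on cones

Cones have been used in a similar way to produce irrational jumping numbers, by Urbinati [Ur] and Ajit [Aj1].

Let $W$ be a smooth projective variety of positive dimension in characteristic zero, with $K_W=\operatorname{div}\omega_W$. Let $L$ be an ample divisor and $d\ge0$ an integer. Put
$$R=\bigoplus_{i\ge0}H^0(W,iL)\,\zeta^i,\qquad X=\operatorname{Spec}R,\qquad\mathfrak a=R_{\ge d}.$$
Then $X$ is normal, and it is smooth outside its vertex. For $d=0$, we have $\mathfrak a=R$.

**Lemma 5.** *Assume that $M_W=L-K_W$ is not big, and fix a sufficiently large integer $l$. The following holds for general $s$. Suppose that, for some $q=p^e>1$, there are*

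- *$c\in H^0(W_s,lL)$,*
- *$\sigma\in H^0(W_s,(q-1)M_W+(d+1-l)L)$, and*
- *a product $a$ of $q-1$ elements of $H^0(W_s,dL)$,*

*such that $\mathcal C^e(\sigma ac\,\omega_W)\ne0$. Then $\mathcal J(X,\mathfrak a)_s\subsetneq\tau(X_s,\mathfrak a_s)$.*

*Proof.* We first show that
$$\mathcal J(X,\mathfrak a)\subseteq R_{\ge d+2}.\tag{8}$$
The natural map $\pi:Y=\operatorname{Spec}_W\bigoplus_{i\geq0}\mathcal O(iL)\to X$ contracts the zero section $E\cong W$. We have $E|_E\sim-L$, and $\operatorname{ord}_Ef$ is the lowest degree occurring in $f$.

Choose a boundary $\Gamma$ that computes $\mathcal J(X,\mathfrak a)$. Let $\Gamma_Y$ be its strict transform, and write
$$K_Y+\Gamma_Y+(1-\nu)E=\pi^*(K_X+\Gamma).$$
Restricting to $E$ gives
$$M_W\sim_{\mathbb Q}(1+\nu)L+\Gamma_Y|_E .$$
Since $\Gamma_Y|_E$ is effective and $M_W$ is not big, we get $\nu\le-1$. Every $f\in\mathcal J(X,\Gamma,\mathfrak a)$ satisfies $\operatorname{ord}_Ef+\nu>d$. This proves (8).

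The ideal $\mathcal J(X,\mathfrak a)$ is trivial outside the vertex, so it contains $R_{\ge l}$ for large $l$. By Lemma 1, for general $s$ we have $(R_s)_{\geq l}\subseteq\tau(X_s,\mathfrak a_s)$. In particular, $c\,\zeta^l$ lies in the test ideal.

Put $j=q+d-l$, so that $\sigma\in H^0(W_s,(1-q)K_W+jL)$. Define an additive map $\phi$ on $R_s$ by
$$\phi(f\zeta^i)=\begin{cases}\dfrac{\mathcal C^e(\sigma f\omega_W)}{\omega_W}\,\zeta^{(i+j)/q}&\text{if }q\mid i+j,\\[2mm]0&\text{otherwise.}\end{cases}$$
We have $\operatorname{div}(\sigma f\omega_W)\ge qK_W-(i+j)L$. So (C1) shows that $\phi$ takes values in $R_s$. Moreover, $\phi(r^qr')=r\phi(r')$, so $\phi\in\operatorname{Hom}(F^e_*R_s,R_s)$.

Since $a\,\zeta^{(q-1)d}\in\mathfrak a_s^{q-1}$, the element $\phi(ac\,\zeta^{(q-1)d+l})$ lies in $\tau(X_s,\mathfrak a_s)$. It is nonzero and has degree $d+1$. By (8), it does not lie in $\mathcal J(X,\mathfrak a)_s$. ∎

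From now on, $(V,M)$ is one of the two pairs in Proposition 4, and $n=\dim V$. Call a prime *special* if the reduction of $M$ there is big. Fix a transcendence basis $x_1,\dots,x_n$ of the function field of $V$. It is separating for general $s$.

### Parts (2) and (3)

Let $W\to V$ be a smooth double cover branched along a sufficiently ample divisor, so that $K_W$ is ample. Let $M_W$ be the pullback of $M$. It is nef and not big, and it is big at almost all special primes. Put $L=K_W+M_W$, which is ample.

Choose $d\ge1$ and a nonzero $y\in H^0(W,dL-\sum_i(x_i)_\infty)$, where $(x_i)_\infty$ is the divisor of poles. Then $yx^\beta\in H^0(W,dL)$ for all $\beta\in\{0,1\}^n$. Choose $l$ large and $0\ne c\in H^0(W,lL)$.

At almost every special prime, bigness provides a nonzero $\sigma$ as in Lemma 5, once $q\gg0$. By (C2),
$$\mathcal C^e(\sigma\,y^{q-1}x^\beta\,c\,\omega_W)\ne0$$
for some $\beta\in\{0,\dots,q-1\}^n$. The function $a=y^{q-1}x^\beta$ is a product of $q-1$ elements of $H^0(W_s,dL)$. So Lemma 5 applies.

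The cone has dimension $n+1$. Thus Proposition 4(a) gives (2), and Proposition 4(b) gives (3). ∎

### Preparation for the unit ideal

When $\mathfrak a=R$, the ideal no longer supplies the monomials $x^\beta$. We obtain them from the branch divisor of a double cover instead.

Let $T$ be smooth and projective, with $K_T=\operatorname{div}\omega_T$. Let $A_T$ be a divisor and $H$ a rational function such that $\operatorname{div}H+2A_T$ is a nonzero smooth effective divisor. The double cover $\rho:W\to T$ given by $z^2=H$ is smooth and connected. The form $\omega_W=\omega_T/z$ has divisor $\rho^*(K_T+A_T)$. In odd characteristic, $z^{-1}=z^{-q}H^{(q-1)/2}$. So every rational function $f$ on $T_s$ satisfies
$$\mathcal C^e(f\omega_W)=z^{-1}\,\mathcal C^e\big(fH^{(q-1)/2}\omega_T\big).\tag{9}$$

Write $K_V=\operatorname{div}\omega_V$. Choose a very ample divisor $A\ge\sum_i(x_i)_\infty$ on $V$ such that
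$$L_0=K_V+A+M$$
is ample. Let $g_0,\dots,g_N$ be a general basis of $H^0(V,2A)$. The corresponding members of $|2A|$ are smooth and meet transversally. In odd characteristic, define functions $G_\alpha$ on $V_s$ by
$$\Big(\sum_{i=0}^Ng_iw_i\Big)^{(q-1)/2}=\sum_{|\alpha|=(q-1)/2}G_\alpha w^\alpha ,$$
where the $w_i$ are indeterminates.

**Lemma 6.** *Fix $l\gg0$ and $0\ne c\in H^0(V,lL_0)$. At almost every special prime $s$, there are $q=p^e\ge l$, a section $\sigma_0\in H^0(V_s,(q-1)M+(1-l)L_0)$, and a multi-index $\alpha$, such that*
$$\mathcal C^e(\sigma_0\,c\,G_\alpha\,\omega_V)\ne0 .$$

*Proof.* Since $M_s$ is big, a nonzero $\sigma_0$ exists for $q\gg0$. By (C2), it suffices to show that the $\kappa(s)$-span of the $G_\alpha$ contains $x^\beta$ for every $\beta\in\{0,\dots,q-1\}^n$.

First let $q=p$. All the multinomial coefficients are nonzero modulo $p$. So the span contains every product of $(p-1)/2$ elements of $H^0(V_s,2A)$. That space contains $x^\beta$ for $\beta\in\{0,1,2\}^n$, and the claim follows in this case.

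In general,
$$\Big(\sum g_iw_i\Big)^{(q-1)/2}=\prod_{j=0}^{e-1}\Big[\Big(\sum g_iw_i\Big)^{(p-1)/2}\Big]^{p^j}.$$
Base $p$ expansions are unique. Therefore every product $\prod_jG_{(j)}^{\,p^j}$, in which each $G_{(j)}$ is a coefficient from the case $q=p$, is one of the $G_\alpha$. Now write $\beta=\sum p^j\beta_j$ in base $p$, and apply the case $q=p$ to each $x^{\beta_j}$. ∎

### Part (1)

Take $(V,M)$ from Proposition 4(a). Let $T=V\times\mathbb P^N$, with affine coordinates $u_1,\dots,u_N$ and hyperplane at infinity $\Pi$. Put
$$\omega_T=\omega_V\wedge du,\qquad A_T=A+\Pi,\qquad H=g_0+\sum_{i=1}^Ng_iu_i^2 .$$

In homogeneous coordinates, the branch divisor is $\sum_{i=0}^Ng_iu_i^2=0$. We check that it is smooth. At a singular point, we would have $u_ig_i=0$ for all $i$, and $\sum u_i^2\,dg_i=0$ in a local trivialization of $2A$. So the $g_i$ with $u_i\ne0$ would all vanish there and have linearly dependent differentials. This contradicts transversality.

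Let $\rho:W\to T$ be the double cover, and put $L=\rho^*(L_0+\Pi)$. This divisor is ample, and
$$M_W=L-K_W=\rho^*\big(M+(N+1)\Pi\big).$$
Since $M$ is not big, neither is $M_W$. We apply Lemma 5 with $d=0$ and $a=1$.

Fix $l\gg0$ and $c$ as in Lemma 6. At almost every prime, that lemma provides $q$, $\sigma_0$ and $\alpha$. Define
$$\gamma_i=q-1-2\alpha_i\quad(1\le i\le N),\qquad\sigma=\sigma_0u^\gamma .$$
Then $\gamma_i\ge0$. Since $q\geq l$, we also have
$$|\gamma|\le N(q-1)\le(q-1)(N+1)+1-l .$$
So $\sigma\in H^0(W_s,(q-1)M_W+(1-l)L)$. Also $c\in H^0(W_s,lL)$.

Expand $H^{(q-1)/2}$ in (9). The term indexed by $\alpha'$ contains $u_i$ with exponent $q-1+2(\alpha'_i-\alpha_i)$. The operator $\mathcal C^e$ kills this term unless all these exponents are congruent to $-1$ modulo $q$. That happens only for $\alpha'=\alpha$. Therefore
$$\mathcal C^e(\sigma c\,\omega_W)=z^{-1}\,\mathcal C^e(\sigma_0\,c\,G_\alpha\,\omega_V)\wedge du\ne0 .$$
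By Lemma 5, the cone $X$ over $(W,L)$ satisfies $\mathcal J(X)_s\subsetneq\tau(X_s)$ at almost every prime. ∎

### Part (4)

Take $(V,M)$ from Proposition 4(b), and let $w_0,\dots,w_N\in\mathbb C$ be algebraically independent. Put
$$T=V_{\mathbb C},\qquad A_T=A,\qquad H=\sum w_ig_i .$$
The branch divisor is smooth by Bertini's theorem. Let $\rho:W\to T$ be the double cover, and put $L=\rho^*L_0$. Then $M_W=\rho^*M$ is not big. Let $X$ be the cone over $(W,L)$, which is a threefold. Fix $l\gg0$ and $c$ as in Lemma 6.

Spread out the data on $V$ over a ring $\Lambda_0$, obtained from the integers of a number field by inverting one element. Take a model of $X$ over $\Lambda\supseteq\Lambda_0[w]$.

For almost every special prime $s_0$ of $\Lambda_0$, choose $q$ and $\sigma_0$ by Lemma 6. At a closed point $s$ of $\operatorname{Spec}\Lambda$ above $s_0$, formula (9) gives
$$z\,\mathcal C^e(\sigma_0c\,\omega_W)=\sum_\alpha w(s)^{\alpha/q}\ \mathcal C^e(\sigma_0\,c\,G_\alpha\,\omega_V).$$
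The forms on the right are defined over $\kappa(s_0)$ and are not all zero. Expand them in a basis of their span, and raise one coordinate of the sum to the $q$-th power. This gives a nonzero polynomial $P_{s_0}\in\kappa(s_0)[w]$ such that the sum is nonzero whenever $P_{s_0}(w(s))\ne0$.

Now let $S\subseteq\operatorname{Spec}\Lambda$ be any dense open subset, shrunk so that Lemma 5 holds on it. Its image in $\operatorname{Spec}\Lambda_0[w]$ contains a dense open subset. That subset meets the fibres over all but finitely many primes of $\Lambda_0$.

By Dirichlet's theorem, there are infinitely many special primes. So $S$ contains a closed point $s$, lying above a special prime $s_0$, with $P_{s_0}(w(s))\ne0$. Lemma 5 gives $\mathcal J(X)_s\subsetneq\tau(X_s)$ at this point. Since $S$ was arbitrary, such points are Zariski dense. ∎
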